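\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dtv}{d_{\mathrm{TV}}}
\newcommand{\NACOND}{\mathsf{NACOND}}
\newcommand{\COND}{\mathsf{COND}}
\newcommand{\Poi}{\operatorname{Poi}}
\newcommand{\Lap}{\operatorname{Lap}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}

\title{Conditional Sampling Is Equivalent to Linear Sketching\\ for Tolerant Problems}
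\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We characterize the power of conditional samples.
Consider any testing or estimation problem on distributions over $[n]$ that tolerates a small change of the input in total variation distance.
We show that the number of non-adaptive conditional samples it requires is polynomially related, up to $\poly\log n$ factors, to the size of its smallest linear sketch.
Adaptive conditional samples correspond in the same way to adaptive linear sketches, and hence to multi-pass turnstile streaming algorithms.
No symmetry or other structure is assumed.
In particular, $\poly\log n$ non-adaptive queries suffice to estimate the distance between two unknown distributions, the distance to independence, and the distance to any class with a small cover.
\end{abstract}

\section{Introduction}

How much access to a probability distribution is needed to answer a question about it?
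\emph{Distribution testing} studies this for distributions over a large domain $[n]$, following Goldreich and Ron~\cite{GR00} and Batu, Fortnow, Rubinfeld, Smith, and White~\cite{BFRSW00} (see~\cite{Can20} for a survey).
With ordinary samples, the answer is usually polynomial in $n$.
At constant accuracy, testing uniformity takes $\Theta(\sqrt n)$ samples~\cite{Pan08}, and testing whether two unknown distributions are equal takes $\Theta(n^{2/3})$~\cite{CDVV14}.
The \emph{tolerant} versions of these problems, which amount to estimating total variation distance, take $\Theta(n/\log n)$~\cite{VV11}.

In the \emph{conditional sampling} model ($\COND$) of Chakraborty, Fischer, Goldhirsh, and Matsliah~\cite{CFGM16} and Canonne, Ron, and Servedio~\cite{CRS15}, the algorithm names a set and receives a sample conditioned on that set.
Uniformity testing then needs $O(1)$ queries~\cite{CRS15}, while equivalence testing and distance estimation need $\tilde\Theta(\log\log n)$~\cite{FJOPS15,CCK24,AFL25}.
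Every property that is invariant under relabeling can be tested with $\poly\log n$ queries, but some other properties still require $\Omega(n)$~\cite{CFGM16}.

Some of these savings survive when all query sets must be fixed in advance, a model denoted $\NACOND$.
Acharya, Canonne, and Kamath~\cite{ACK18} proved that uniformity testing then needs $\Omega(\log n)$ queries.
Kamath and Tzamos~\cite{KT19} gave the first polylogarithmic equivalence tester, and Kamath~\cite{Kam26} recently obtained the tight bound $\tilde\Theta(\log n/\eps^2)$.

These results either treat one problem at a time or rely on symmetry.
They leave two general questions open.
Which problems can be solved with few conditional samples?
For which of them is adaptivity needed?

One limit on the model comes from streaming.
Gouleakis, Tzamos, and Zampetakis~\cite{GTZ17} observed that a pass over a data stream can answer a conditional query.
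With $\ell_1$ samplers~\cite{MW10,JST11}, a small \emph{linear sketch} of the input can do so too.
However, sketches appear to be much stronger than samples: a sketch reads every coordinate, computes exactly, and can exploit cancellations.
We show that on tolerant problems this extra strength is worth only a polynomial.

\section{Results and Discussion}

A \emph{problem} $\cR$ assigns a set of acceptable outputs to each tuple of $k$ distributions over $[n]$.
Its \emph{relaxation} $\cR^\eps$ accepts any output that is acceptable for some tuple within total variation distance $\eps$ of the input, in each component.
A sketch is given each distribution as a vector of nonnegative integer counts with sum at most $2M$.
Section~\ref{sec:prelim} has the full definitions.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following holds for $n\ge2$, $0<\eps\le1/2$, and $M\ge(kn/\eps)^C$.
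Suppose that an $r$-round, $s$-bit linear sketch solves $\cR$ with probability $\pi$.
Then $\cR^\eps$ can be solved with probability $\pi-\eps$ using $\poly(s,k,\log n,1/\eps)$ conditional samples. Moreover:
\begin{enumerate}
\item[(a)] if $r=1$, the queries are non-adaptive;
\item[(b)] in general, the queries are made in $O(r\log(kn/\eps))$ batches.
\end{enumerate}
\end{theorem}

The polynomial is the same for all problems.
The converse is a routine use of $\ell_1$ samplers.

\begin{proposition}\label{prop:converse}
If $Q$ conditional samples in $r$ batches solve $\cR$ with probability $\pi$, then an $r$-round linear sketch of $\poly(Q,\log(nM),1/\eps)$ bits solves $\cR$ with probability $\pi-\eps$.
\end{proposition}

Combining these with the known equivalence between sketching and turnstile streaming~\cite{LNW14,AHLW16} gives the characterization summarized in Table~\ref{tab:models}.

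\begin{corollary}\label{cor:equiv}
Let $k$ be constant, $\eps\le1/4$, and $M=\lceil(kn/\eps)^C\rceil$.
Let $F$ be any real function of $k$ distributions with $|F(\mathbf p)-F(\mathbf q)|\le\max_a\dtv(p^a,q^a)$.
If $F$ can be estimated within $\alpha$ at cost $s$ in one model of Table~\ref{tab:models}, then it can be estimated within $\alpha+\eps$ at cost $\poly(s,\log n,1/\eps)$ in every model of the same column.
The same holds for tolerant testing of any property, with the two thresholds each moved apart by $\eps$.
All success probabilities are $2/3$.
\end{corollary}

\begin{table}[H]
\centering\small
\begin{tabular}{@{}llcc@{}}
\toprule
Model & Cost & Non-adaptive & Adaptive\\
\midrule
Conditional samples & queries & $\NACOND$ & $\COND$\\
Linear sketches & bits & one round & many rounds\\
Turnstile streams & passes $\times$ bits & one pass & many passes\\
\bottomrule
\end{tabular}
\caption{On tolerant problems, models in the same column are polynomially equivalent. The new direction is from the second row to the first.}
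\label{tab:models}
\end{table}

Thus every sketch for a tolerant problem yields a non-adaptive algorithm.
Here are three examples.

\begin{corollary}\label{cor:apps}
Each of the following can be estimated within $O(\eps)$, with probability $2/3$, from non-adaptive conditional samples.
\begin{enumerate}
\item[(i)] $\dtv(Ap,Bq)$, for unknown $p,q$ and known channels $A,B$ into a finite alphabet of any size, using $\poly(\log n,1/\eps)$ queries. This includes $\dtv(p,q)$.
\item[(ii)] The distance from a distribution over $[n]^{m}$ to the product of its marginals, for any constant $m$, using $\poly(\log n,1/\eps)$ queries.
\item[(iii)] The distance from $p$ to any class of distributions that has an $\eps$-cover of size $2^t$, using $\poly(t,\log n,1/\eps)$ queries.
\end{enumerate}
\end{corollary}

We know of no published polylogarithmic $\NACOND$ bound for any of these tasks, even for estimating the distance to uniformity.
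In the other direction, Theorem~\ref{thm:main} turns every conditional sampling lower bound for a tolerant problem into a sketching and turnstile streaming lower bound.
Fei, Minzer, and Wang~\cite{FMW26} lift query lower bounds to streaming for constraint satisfaction problems.
Their results hold even without deletions, whereas ours need deletions but cover all tolerant problems.

The characterization also locates the power of adaptivity: up to polynomial factors, it helps conditional sampling exactly when it helps sketching.
The gap can be far larger than the one for equivalence testing.
Let $p$ be uniform on the $m$ edges of a bounded-degree graph, and ask whether the graph has no triangles or $\Omega(m)$ of them.
Two batches and $O(1)$ queries suffice: sample edges, then sample edges incident to their endpoints.
One-round sketches need $\Omega(m^{1/3})$ bits~\cite{KKP18}, so Proposition~\ref{prop:converse} shows that $\NACOND$ needs $m^{\Omega(1)}$ queries.

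We note the limits of the result.
Some relaxation is necessary, since an $O(\log M)$-bit sketch can decide whether $p=q$ exactly.
We bound queries and not running time, and our polynomial is too large to recover sharp bounds such as that of~\cite{Kam26}.
The sketch must handle weighted inputs.
As in~\cite{LNW14,AHLW16}, streaming algorithms must handle streams of any length (see~\cite{KP20,JLY26} for the role of this assumption).
The question we find most interesting is whether deletions are needed at all: can $\COND$ simulate every \emph{insertion-only} streaming algorithm for a tolerant problem?

\subsection{Techniques}

Samples cannot determine the sketch of $p$.
We instead add a little noise to $p$ and \emph{sample from the distribution} of the sketch of the noisy vector.
The noise must be independent of the sketch's random seed, since otherwise the sketch has no reason to be correct.

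\paragraph{Non-adaptive simulation.}
View the sketch as assigning to each symbol a column in a group of size $2^s$.
Scan the symbols, and call one an \emph{anchor} if its column is not a $\{0,\pm1\}$-combination of the columns of earlier anchors.
There are at most $s$ anchors (Lemma~\ref{lem:anchors}).
Rewriting all columns in terms of the anchors shows that the sketch is determined by the masses of $2s$ sets.
We can only approximate these masses, but Laplace noise on an anchor hides an error in its coefficient (Lemma~\ref{lem:mask}).

The difficulty is that the anchors depend on the seed, so the noise must be spread over all $n$ symbols.
We give the $t$-th symbol noise proportional to $1/t$, which costs only a logarithmic factor in total.
The key step is to find one ordering in which \emph{every} symbol becomes a combination of anchors after $s$ steps in expectation (Lemma~\ref{lem:order}).
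Symbols not yet expressed at position $t$ then have expected mass at most $s/t$.
Hence an inverse polynomial \emph{relative} error is already below the noise, and conditional samples can provide that accuracy (Lemma~\ref{lem:weigh}).

\paragraph{Adaptive simulation.}
An adaptive sketch can locate the mass of $p$ and then measure it precisely, so the noise must now depend on $p$.
We draw about $2^l$ points from $p$ at each level $l$ and give each noise proportional to $2^{-l}$.
There are too many points to generate, but only polynomially many matter individually to a given measurement.
Conditional samples let us generate those on demand.
A second obstacle is that each measurement must be sampled conditioned on earlier answers, which may have probability $2^{-s}$.
Closeness in total variation is too weak for this, so we approximate every probability multiplicatively (Lemma~\ref{lem:pointwise}).

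Several ingredients are borrowed.
Anchors form a \emph{dissociated set}, a standard notion in additive combinatorics~\cite{TV06} that enters streaming through Chang's lemma in~\cite{HLY19}.
They play a role similar to barycentric spanners~\cite{AK08}.
Hiding errors under Laplace noise comes from differential privacy~\cite{DMNS06}.
Comparing masses against random sets at all scales follows~\cite{FJOPS15,KT19,AFL25,Kam26}.

\subsection*{AI Disclosure}
The results and text of this paper were produced by an AI model.

\section{Preliminaries}\label{sec:prelim}

The input is a tuple $\mathbf p=(p^1,\dots,p^k)$ of distributions over $[n]$.
We write $p(S)=\sum_{i\in S}p(i)$ and $\dtv(p,q)=\frac12\|p-q\|_1$.
The notation $a=e^{\pm\delta}b$ means $e^{-\delta}b\le a\le e^\delta b$.

\begin{definition}[Conditional sampling]
A query names one input distribution $p$ and a nonempty set $S$.
It returns $i\in S$ with probability $p(i)/p(S)$, or a uniform element of $S$ if $p(S)=0$.
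Queries in a \emph{batch} may depend only on answers from earlier batches.
A $\NACOND$ algorithm uses one batch.
\end{definition}

A tuple $\mathbf x=(x^1,\dots,x^k)\in\Z^{kn}$ is \emph{valid} if $x^a\ge0$ and $0<\|x^a\|_1\le2M$ for all $a$.
It represents the distributions $x^a/\|x^a\|_1$.

\begin{definition}[Linear sketch]
An $r$-round, $s$-bit linear sketch draws a seed $\omega$, which selects a decision tree of depth at most $r$.
Each internal node holds a homomorphism $\phi$ from $\Z^{kn}$ to a finite abelian group $G$, and branches on $\phi(\mathbf x)$.
Each leaf holds an output.
Along every path, $\sum\log_2|G|\le s$.
The sketch solves $\cR$ with probability $\pi$ if, on each valid input, its output is acceptable with probability at least $\pi$.
\end{definition}

This covers integer matrices with bounded entries, by working modulo a large enough integer, as well as sketches over finite fields.
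A \emph{turnstile stream} is a finite sequence of updates $\pm e_i\in\Z^{kn}$.
Given its seed, an $s$-bit streaming algorithm runs an automaton with $2^s$ states in each pass, starting from a state determined by the previous pass.
It must be correct on every stream whose sum is valid.

\subsection{Useful Tools}

\paragraph{Anchors.}
For a homomorphism $\phi:\Z^n\to G$, write $\phi_i=\phi(e_i)$.
A list $D$ of symbols \emph{spans} $i$ if $\phi_i=\sum_{d\in D}c_d\phi_d$ for some $c_d\in\{-1,0,1\}$.
To \emph{scan} a sequence of symbols, start with $D$ empty and append each symbol that the current $D$ does not span.
The members of $D$ are the \emph{anchors}.
Note that a symbol is spanned once it has been scanned.

\begin{lemma}\label{lem:anchors}
If $|G|\le2^s$, then a scan produces at most $s$ anchors.
\end{lemma}
\begin{proof}
If two subsets of $D$ had the same sum in $G$, the last anchor in their symmetric difference would be spanned by earlier anchors.
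So the $2^{|D|}$ subset sums are distinct.
\end{proof}

\paragraph{Laplace noise.}
Let $Z\sim\Lap(b)$ mean that $\Prob[Z=z]\propto e^{-|z|/b}$ for $z\in\Z$.
Summing geometric series gives $\E e^{\theta Z}=\bigl(1-\sinh^2(\theta/2)/\sinh^2(1/(2b))\bigr)^{-1}$ for $|\theta|<1/b$, and
\begin{equation}\label{eq:lap}
\Prob[|Z|>tb]\le2e^{-t},\qquad \E e^{\theta Z}\le e^{2\theta^2b^2}\quad\text{for }|\theta|b\le1/2.
\end{equation}

\begin{lemma}\label{lem:mask}
Let $Z_d\sim\Lap(b_d)$ for $d\in D$ and a random $W\in G$ be independent.
For $y\in\Z^D$, let $h_y$ be the law of $W+\sum_d(y_d+Z_d)\phi_d$.
If $\Delta=\sum_d|y_d-y'_d|/b_d$, then $h_y=e^{\pm\Delta}h_{y'}$ pointwise, and $\dtv(h_y,h_{y'})\le\Delta$.
\end{lemma}
\begin{proof}
The laws of $y+Z$ and $y'+Z$ agree pointwise up to a factor $e^{\pm\Delta}$.
Applying the same randomized map to both preserves this.
The distance is therefore at most $1-e^{-\Delta}\le\Delta$.
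\end{proof}

\paragraph{Weighing sets.}
Conditional samples cannot estimate the mass of every set multiplicatively.
For instance, they fail on the smaller atom of a very biased coin.
They can do so down to a resolution $1/N$ below which the symbols have little total mass.
We prove the following in Appendix~\ref{app:weigh}.

\begin{lemma}\label{lem:weigh}
For $0<\eta\le2^{-10}$ there are procedures \textsc{Calibrate} and \textsc{Weigh}, each making $\poly(\log n,1/\eta)$ queries to $p$.
\textsc{Calibrate} outputs a power of two $N\le(n/\eta)^3$.
With probability at least $1-\eta$ it \emph{succeeds}, meaning that both of the following hold.
\begin{enumerate}
\item[(i)] The \emph{light} symbols, those with $p(i)<1/N$, have total mass at most $\eta$.
\item[(ii)] For each set $S$, with probability at least $1-\eta$ over its own samples, \textsc{Weigh}$(S)$ is \emph{accurate}: it returns $\hat p(S)\ge0$ with $|\hat p(S)-p(S)|\le\eta\,(p(S)+1/N)$.
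\end{enumerate}
The query sets depend only on the coins of \textsc{Calibrate} and, for \textsc{Weigh}$(S)$, on $S$.
\end{lemma}

We call the remaining symbols \emph{heavy}. There are at most $N$ of them.

\section{The Algorithm}\label{sec:alg}

We first fix conventions for both parts of Theorem~\ref{thm:main}.
If $s>n$, then $O(k^2n/\eps^4)$ ordinary samples from each distribution learn all of them within $\eps$, with probability $1-\eps$.
We can then run the sketch on the histograms.
So assume $1\le s\le n$.
For a large absolute constant $C_0$, let $u$ be the least power of two that is at least $C_0ks\log_2(2n)/\eps$, and set
\[
\sigma=u^{-4},\qquad\eta=u^{-25}.
\]
By the choice of $C$ we may assume $M\ge(nu)^{100}$.
Constants hidden in our error bounds do not depend on $C_0$, so an error probability of $O(1/u)$ is at most $\eps$.

Call $X\in\Z^n$ \emph{faithful} to $p$ if $X\ge0$ and $\|X-Mp\|_1\le\eps M$.
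Then $0<\|X\|_1\le2M$ and $\dtv(X/\|X\|_1,p)\le\eps$.
In both parts we will exhibit a random input $\mathbf X=(X^1,\dots,X^k)$ with three properties:
\begin{enumerate}
\item[(P1)] $\mathbf X$ is independent of the seed $\omega$.
\item[(P2)] With probability $1-O(1/u)$, each $X^a$ is faithful to $p^a$.
\item[(P3)] The outputs of our algorithm and of the sketch on $\mathbf X$ are within $O(1/u)$ in total variation.
\end{enumerate}
By (P1) and (P2), the output of the sketch on $\mathbf X$ is acceptable for $\cR^\eps$ with probability $\pi-O(1/u)$.
By (P3), so is ours.

Now suppose $r=1$.
The seed determines one homomorphism, which we write as $\mathbf x\mapsto\sum_a\phi^a(x^a)$.
We treat each $a$ separately and independently, and drop the superscript.
Given an ordering of $[n]$, scan it and let $\tau(i)\in\{0,\dots,n\}$ be the number of symbols scanned when $i$ first becomes spanned.

\begin{lemma}\label{lem:order}
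There is an ordering of $[n]$, depending only on the law of $\phi$, such that $\E_\omega[\tau(i)]\le s$ for every symbol $i$.
\end{lemma}

Relabel the symbols so that this ordering is $1,2,\dots,n$.
Given $\omega$, let $D$ be the set of anchors, and for each $i$ fix coefficients $c_{id}\in\{-1,0,1\}$ with
\begin{equation}\label{eq:rep}
\phi_i=\sum_{d\in D}c_{id}\phi_d,\qquad c_{id}=0\text{ whenever }d>\tau(i).
\end{equation}
Define
\[
S_d^\pm=\{i:c_{id}=\pm1\},\qquad b_t=\sigma M/t,\qquad w_t=\lceil ub_t\rceil.
\]
The shift $w_t$ will keep the noise nonnegative.

\begin{algorithm}[H]
\caption{Simulating a one-round sketch with non-adaptive conditional samples}\label{alg:main}
\begin{algorithmic}[1]
\State Draw the seed $\omega$.
\For{each input distribution $p=p^a$, with $\phi=\phi^a$}
\State Run \textsc{Calibrate}, and run \textsc{Weigh} on $S_d^+$ and $S_d^-$ for all $d\in D$.
\State Set $\hat y_d=\lfloor M(\hat p(S_d^+)-\hat p(S_d^-))\rfloor$ if $d\le u^3N$, and $\hat y_d=0$ otherwise.
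\State Draw independent $Z_t\sim\Lap(b_t)$ for $t\in[n]$.
\State Set $\hat g^a=\sum_{d\in D}\hat y_d\phi_d+\sum_{t=1}^n(w_t+Z_t)\phi_t$.
\EndFor
\State \Return the output of the sketch on the measurement $\hat g^1+\dots+\hat g^k$.
\end{algorithmic}
\end{algorithm}

All query sets are determined by $\omega$ and the coins of \textsc{Calibrate}, so the algorithm is non-adaptive.
It performs $k$ calibrations and at most $2ks$ weighings, for a total of $\poly(u)$ queries.

\section{Analysis of Algorithm~\ref{alg:main}}

\subsection{A Greedy Ordering}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Suppose $i_1,\dots,i_{t-1}$ have been chosen.
Let $U_{t-1}$ be the random set of symbols that are not spanned after scanning them.
Choose $i_t$ among the remaining symbols to maximize $\Prob[i_t\in U_{t-1}]$.
Symbols already chosen are never in $U_{t-1}$, so this is also the maximum over $[n]$.
The symbol $i_t$ becomes an anchor exactly when $i_t\in U_{t-1}$.
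Hence, for every $i$,
\[
\E[\tau(i)]=\sum_{t=1}^n\Prob[i\in U_{t-1}]\le\sum_{t=1}^n\Prob[i_t\in U_{t-1}]=\E|D|\le s,
\]
where the last step is Lemma~\ref{lem:anchors}.
\end{proof}

\subsection{The Perturbed Input}

For fresh independent $Z'_t\sim\Lap(b_t)$, let
\[
X_t=\lfloor Mp(t)\rfloor+w_t+Z'_t.
\]
The ordering does not depend on the realized seed, so (P1) holds.
By \eqref{eq:lap}, except with probability $2ne^{-u}\le u^{-2}$ we have $|Z'_t|\le w_t$ for all $t$.
In that case $X\ge0$ and
\[
\|X-Mp\|_1\le3n+2u\sigma M(1+\ln n)\le3M/u^2\le\eps M.
\]
A union bound over the $k\le u$ distributions gives (P2).

\subsection{Hiding the Estimation Error}

Let $y_d=\sum_ic_{id}\lfloor Mp(i)\rfloor$.
By \eqref{eq:rep},
\[
\phi(X)=\sum_{d\in D}y_d\phi_d+\sum_{t=1}^n(w_t+Z'_t)\phi_t.
\]
This is the formula for $\hat g$ with $y$ in place of $\hat y$.
By Lemma~\ref{lem:mask}, given $\omega$ and $\hat y$, the laws of $\phi(X)$ and $\hat g$ are within total variation distance
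\[
\Delta=\frac1{\sigma M}\sum_{d\in D}d\,|y_d-\hat y_d|.
\]

Condition on the outcome of a successful calibration, which is independent of $\omega$.
Except with probability $2s\eta$, all weighings are accurate.
By Lemma~\ref{lem:order} and Markov's inequality, except with probability $N\cdot s/(u^3N)\le u^{-2}$, every heavy symbol has $\tau(i)\le u^3N$.
Assume both events, and write $S_d=S_d^+\cup S_d^-$.
Recall that $i\in S_d$ implies $d\le\tau(i)$.
\begin{itemize}
\item If $d\le u^3N$, then $|y_d-\hat y_d|\le n+1+\eta M(p(S_d)+2/N)$.
\item If $d>u^3N$, then $S_d$ contains only light symbols and $|y_d-\hat y_d|\le Mp(S_d)$.
\end{itemize}
Summing over the at most $s$ anchors gives
\[
\sigma\Delta\le\frac{sn(n+1)}M+2s\eta u^3+\eta s\sum_ip(i)\tau(i)+s\sum_{i\text{ light}}p(i)\tau(i).
\]
By Lemmas~\ref{lem:order} and~\ref{lem:weigh}(i), the last two terms each have expectation at most $\eta s^2$.
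The right side therefore has expectation $O(\eta u^4)$, and $\E[\min(1,\Delta)]=O(u^{-2})$ overall.

Given $\omega$, the $k$ elements $\hat g^a$ are independent, and so are the $k$ elements $\phi^a(X^a)$.
Thus $(\omega,\sum_a\hat g^a)$ and $(\omega,\sum_a\phi^a(X^a))$ are within $O(k/u^2)=O(1/u)$ in total variation.
This proves (P3), and with it Theorem~\ref{thm:main}(a).

\section{Adaptive Sketches}\label{sec:adaptive}

We now prove Theorem~\ref{thm:main}(b).
Section~\ref{sec:points} builds the perturbed input from random points.
Section~\ref{sec:measure} approximates the law of one measurement, assuming an oracle that lists these points.
Section~\ref{sec:finish} follows the decision tree and then implements the oracle.

Deleting measurements into the trivial group, we may assume $r\le s$.
By induction on the depth, each tree has at most $2^s$ leaves, and hence fewer than $2^s$ internal nodes.
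For an internal node $v$, let $\Phi_v$ be the tuple of all homomorphisms on the path from the root to $v$, inclusive.
This is a homomorphism into a group of size at most $2^s$, and we write $\Phi_v(\mathbf x)=\sum_a\Phi_v^a(x^a)$.
Identify $v$ with the list of answers leading to it.
The sketch reaches $v$ and then receives answer $g$ if and only if $\Phi_v(\mathbf x)=(v,g)$.

Our algorithm starts by running \textsc{Calibrate} on each distribution.
At a cost of $k\eta$ in error probability, we condition on successful outcomes.
We again drop the superscript $a$ until Section~\ref{sec:finish}.

\subsection{The Perturbed Input}\label{sec:points}

Define $J$ by $2^J=u^4N$.
Then $2^J\le n^3u^{79}$, so $J\le u/4$.
For each \emph{level} $l\in\{0,\dots,J\}$ and symbol $i$, independently create $\Poi(2^lp(i))$ \emph{points} with symbol $i$.
Let $\Pi$ be the collection of all points, and let $\Pi_l(S)$ count the points of level $l$ with symbol in $S$.
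Set
\[
b_l=\sigma M2^{-l},\qquad w_l=\lceil ub_l\rceil\ \ (l<J),\qquad w_J=\lceil M2^{-J}\rceil,
\]
so that $ub_l\le w_l\le2M2^{-l}$ for all $l$.
Give each point $z$ of level $l$ the weight $w_l+Z_z$, with independent $Z_z\sim\Lap(b_l)$.
Let $X_i$ be the total weight of the points with symbol $i$.
Level $J$ thus carries an empirical copy of $Mp$, and everything else is noise.

Property (P1) is immediate.
The expected number of points is below $2^{J+1}$.
So except with probability $2^{J+2}e^{-u}\le u^{-2}$, each point of level $l$ has $|Z_z|\le ub_l$, for all $l$.
In that case $X\ge0$ and
\[
\|X-Mp\|_1\le M\sum_i\bigl|2^{-J}\Pi_J(\{i\})-p(i)\bigr|+\sum_{l=0}^J\Pi_l([n])\,(2ub_l+1).
\]
In the first sum, heavy symbols contribute at most $\sum_{i\text{ heavy}}\sqrt{p(i)2^{-J}}\le\sqrt{N2^{-J}}=u^{-2}$ in expectation, and light symbols at most $2\eta$.
The second sum has expectation at most $2u(J+1)\sigma M+2^{J+1}=O(M/u^2)$.
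By Markov's inequality, $X$ is faithful except with probability $O(1/(\eps u^2))$.
Since $k/\eps\le u$, this gives (P2).

\subsection{Approximating One Measurement}\label{sec:measure}

Suppose for now that we have an oracle \textsc{List}$(l,S)$ returning the points of level $l$ with symbol in $S$.
It does not reveal their weights.
Let $\phi=\Phi_v^a$ for some node $v$, and let $\nu$ be the law of $\phi(X)$ given $\Pi$.
We approximate $\nu$ as follows.

Define $K$ by $2^K=u^{18}$, and put $B_l=[n]$ for $l<0$.
For $l=0,\dots,J$ in turn:
\begin{enumerate}
\item Call \textsc{List}$(l,B_{l-K-1})$. The points returned are \emph{exposed}, and all other points of level $l$ are \emph{hidden}.
\item Continue the scan with these exposed points, in increasing order of symbol.
\item Let $B_l$ be the set of symbols not yet spanned.
\end{enumerate}
Each anchor $d$ is an exposed point, whose level we denote by $j_d$.
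The sets $B_l$ are decreasing.
Exposed points of level $l$ have been scanned, and hidden ones lie outside $B_{l-K-1}\supseteq B_l$.
Therefore
\begin{equation}\label{eq:miss}
\Pi_l(B_l)=0.
\end{equation}

For $i\notin B_J$, let $l$ be the first level with $i\notin B_l$.
Take the lexicographically first representation $\phi_i=\sum_dc_{id}\phi_d$, with $c_{id}\in\{-1,0,1\}$, that uses only anchors of level at most $l$.
Define
\[
S_{d,l}^\pm=\{i\notin B_{l-K-1}:c_{id}=\pm1\}.
\]
Then $S_{d,l}^\pm\subseteq B_{j_d-1}$, and this set is empty unless $l>j_d+K$.
For a point $z$, let $l_z$ be its level, and let $\phi_z$ and $c_{zd}$ refer to its symbol.
Rewriting the hidden points in terms of the anchors gives
\begin{equation}\label{eq:decomp}
\phi(X)=\sum_{z\text{ exposed}}(w_{l_z}+Z_z)\phi_z+\sum_{d\in D}(y_d+V_d)\phi_d,
\end{equation}
where
\[
y_d=\sum_{l>j_d+K}w_l\bigl(\Pi_l(S_{d,l}^+)-\Pi_l(S_{d,l}^-)\bigr),\qquad V_d=\sum_{z\text{ hidden}}c_{zd}Z_z.
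\]
We weigh the sets $S_{d,l}^\pm$ and put
\[
\hat y_d=\Bigl\lfloor\sum_{l>j_d+K}w_l2^l\bigl(\hat p(S_{d,l}^+)-\hat p(S_{d,l}^-)\bigr)\Bigr\rfloor.
\]
For $y'\in\Z^D$, let $h_{y'}$ be the law of the right side of \eqref{eq:decomp} with $y'$ in place of $y+V$, over the noise of the exposed points.
Our approximation is $\hat\nu=h_{\hat y}$, which we can compute without further queries.

The sets above depend on $\Pi$, so we control them with a union bound.
Fix $\omega$.
The sets $B_l$ and $S_{d,l}^\pm$ are determined by the node $v$ and by a list of at most $s$ anchors with their levels.
Let $\mathcal A$ consist of $[n]$ and all sets arising from any node and any such list.
Then $\mathcal A$ does not depend on $\Pi$, and
\[
|\mathcal A|\le1+2^s\,(n(J+1)+1)^s\,(J+1)(2s+1)=e^{O(u\log u)}.
\]
Call $\Pi$ \emph{good} if
\begin{equation}\label{eq:good}
|\Pi_l(S)-2^lp(S)|\le u\sqrt{2^lp(S)}+u^2\qquad\text{for all }S\in\mathcal A,\ 0\le l\le J.
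\end{equation}
By Bernstein's inequality for Poisson variables, each condition fails with probability at most $2e^{-u^2/2}$.
So $\Pi$ is good except with probability $u^{-2}$.
For good $\Pi$, \eqref{eq:miss} and \eqref{eq:good} imply
\begin{equation}\label{eq:shrink}
2^lp(B_l)\le3u^2,
\end{equation}
which also holds trivially for $l<0$.

\begin{lemma}\label{lem:pointwise}
If $\Pi$ is good and all weighings are accurate, then $\hat\nu=e^{\pm O(u^{-2})}\nu$ pointwise.
\end{lemma}
\begin{proof}
Given $\Pi$, the vector $V$ is independent of the noise of the exposed points, so $\nu=\E_V[h_{y+V}]$.
Lemma~\ref{lem:mask} gives $h_{y+V}=e^{\pm(\Delta+\Gamma)}h_{\hat y}$, where
\[
\Delta=\sum_d\frac{|y_d-\hat y_d|}{b_{j_d}},\qquad\Gamma=\sum_d\frac{|V_d|}{b_{j_d}}.
\]
It suffices to show that $\Delta=O(u^{-2})$ and $\E e^\Gamma\le e^{O(u^{-2})}$, because $\E e^{-\Gamma}\ge1/\E e^\Gamma$ by Jensen's inequality.

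Fix an anchor $d$ of level $j$, a level $l>j+K$, and $S=S_{d,l}^\pm$.
Since $S\subseteq B_{j-1}$, \eqref{eq:shrink} gives $p(S)\le6u^22^{-j}$.
By \eqref{eq:good}, the accuracy of the weighing, and $2^j\le u^4N$,
\[
|\Pi_l(S)-2^l\hat p(S)|=O\bigl(u^22^{(l-j)/2}+\eta u^42^{l-j}\bigr).
\]
Multiply by $w_l/b_j\le2u^42^{j-l}$, and sum over $l$ and the two signs.
Including the rounding error, we obtain
\[
\frac{|y_d-\hat y_d|}{b_j}=O\bigl(u^62^{-K/2}+\eta u^8J\bigr)+\frac1{b_j}=O(u^{-3}).
\]
There are at most $s\le u$ anchors, so $\Delta=O(u^{-2})$.

Next, by \eqref{eq:good}, $V_d$ has $O(u^22^{l-j})$ nonzero terms at each level $l>j+K$, and each is an independent $\Lap(b_l)$ variable.
Apply \eqref{eq:lap} with $\theta=\pm u^3/b_j$, which satisfies $|\theta|b_l=u^32^{j-l}\le1/2$.
This yields
\[
\E e^{\theta V_d}\le\exp\Bigl(\sum_{l>j+K}O(u^22^{l-j})\,u^64^{j-l}\Bigr)=\exp\bigl(O(u^82^{-K})\bigr)\le2.
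\]
Hence $\E\exp(u^3|V_d|/b_j)\le4$.
Since $|D|\le s\le u^3$, H\"older's inequality gives $\E e^\Gamma\le4^{s/u^3}=e^{O(u^{-2})}$.
\end{proof}

\subsection{Completing the Simulation}\label{sec:finish}

\paragraph{Following the tree.}
Consider first an \emph{ideal} algorithm, which has the \textsc{List} oracle for independent collections $\Pi^1,\dots,\Pi^k$.
It draws $\omega$ and starts at the root.
At a node $v$, it computes $\hat\nu^a$ for each $\Phi_v^a$ and forms the convolution $\hat\nu_v=\hat\nu^1*\dots*\hat\nu^k$.
It then moves to child $g$ with probability proportional to $\hat\nu_v(v,g)$, aborting if all these values are zero.
At a leaf, it returns that leaf's output.

Fix $\omega$ and good collections $\Pi^1,\dots,\Pi^k$.
The law of $\Phi_v(\mathbf X)$ is $\nu_v=\nu^1*\dots*\nu^k$.
So conditioned on reaching $v$, the sketch run on $\mathbf X$ moves to child $g$ with probability proportional to $\nu_v(v,g)$.
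If the weighings are accurate, Lemma~\ref{lem:pointwise} gives $\hat\nu_v=e^{\pm O(k/u^2)}\nu_v$.
The two transition laws are then within $O(k/u^2)$ in total variation.
A run has at most $r$ steps and $2rks(J+1)\le u^3$ weighings, where $J$ now denotes the largest of its $k$ values.
Coupling the two walks step by step, and allowing for collections that are not good, we find that their outputs are within
\[
O(rk/u^2)+\eta u^3+k/u^2=O(1/u).
\]

\paragraph{Implementing \textsc{List}.}
The ideal algorithm sees $\Pi$ only through \textsc{List}, so its points can be generated on demand.
For each distribution and level $l$, keep the union $F_l$ of the sets listed so far, together with their points.
On a call \textsc{List}$(l,B)$, put $S=B\setminus F_l$.
The multiplicities of distinct symbols are independent.
Hence, given the history, the new points are $\Poi(2^lp(S))$ independent samples from $p$ conditioned on $S$.

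The \emph{real} algorithm runs \textsc{Weigh}$(S)$, draws a count from $\Poi(2^l\hat p(S))$, and makes that many queries to $S$.
It aborts if the count exceeds $7u^{20}$.
If $S$ is empty, it adds no points.

When the collections are good, \eqref{eq:shrink} shows that each call in the ideal run has $2^lp(B)\le3u^22^{K+1}=6u^{20}$.
By \eqref{eq:good}, it also returns at most $7u^{20}$ points.
Recall that $\dtv(\Poi(\lambda),\Poi(\lambda'))\le|\lambda-\lambda'|$.
So at any call with $2^lp(B)\le6u^{20}$, the real and ideal counts can be coupled to agree except with probability
\[
\eta+\eta\,(6u^{20}+2^l/N)=O(u^{-5}).
\]
When the counts agree, we couple the samples to agree too.
There are at most $rk(J+1)\le u^2$ calls.
The real and ideal runs therefore agree except with probability $O(u^{-3})+k/u^2=O(1/u)$.
This proves (P3).

The real algorithm makes $\poly(u)$ queries.
The $k$ distributions can be processed in parallel.
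At each node, every level takes two batches, and the final weighings take one more.
In total this is $O(rJ)=O(r\log(kn/\eps))$ batches, which completes the proof of Theorem~\ref{thm:main}.

\section{The Converse and Applications}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
We use $\ell_1$ samplers~\cite{MW10,JST11} in the following form.
For $\delta>0$, there is a one-round linear sketch of $\poly(\log(nM),1/\delta)$ bits with this guarantee: on any nonzero $x\in\Z^n$ with $\|x\|_1\le2M$, its output is within total variation distance $\delta$ of the distribution $|x_i|/\|x\|_1$.
To answer a query $S$, apply an independent sampler with $\delta=\eps/Q$ to the restriction of $x$ to $S$.
One further counter, $\sum_{i\in S}x_i$, detects sets of mass zero.
Each batch takes one round.
\end{proof}

An $r$-round, $s$-bit sketch is an $r$-pass streaming algorithm with $O(s)$ bits of memory.
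The reverse implication is due to Li, Nguyen, and Woodruff~\cite{LNW14} and Ai, Hu, Li, and Woodruff~\cite{AHLW16}.
Appendix~\ref{app:stream} proves it in the form we need.

\begin{lemma}\label{lem:stream}
If an $r$-pass, $s$-bit turnstile streaming algorithm solves $\cR$ with probability $\pi$, then so does an $r$-round, $r^2s$-bit linear sketch.
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Raise the success probability to $0.99$ by taking the median or majority of $O(1)$ parallel runs.
Then apply Theorem~\ref{thm:main}, Proposition~\ref{prop:converse}, or Lemma~\ref{lem:stream}, passing through the sketching model if needed.
Moving the input by $\eps$ changes $F$, or the distance to a property, by at most $\eps$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:apps}]
Each quantity is $O(1)$-Lipschitz, so by Theorem~\ref{thm:main}(a) it suffices to give a one-round sketch.
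We may assume that $\eps$ is below a small constant.

We use Indyk's estimator~\cite{Ind06}.
If $g$ has independent standard Cauchy entries, then $\langle g,v\rangle$ is distributed as $\|v\|_1$ times a standard Cauchy variable.
The median of $T=O(\eps^{-2}\log(1/\delta))$ independent copies of $|\langle g,v\rangle|$ is $(1\pm\eps)\|v\|_1$ with probability $1-\delta$.

For (i), take $v=Ap-Bq$ and $\delta=1/100$.
The columns of $A$ and $B$ are probability vectors, so each entry of $A^{\top}g$ and $B^{\top}g$ is standard Cauchy.
With probability $0.99$, all these entries, over all $T$ copies, have magnitude $O(Tn)$.
Rounding them to multiples of $\eps$ changes $\langle g,v\rangle$ by at most $2\eps$.
We store the rounded inner products with the two count vectors, along with the two total counts.
This takes $O(T\log(TnM/\eps))$ bits.

For (iii), use the same sketch of $p$, with $A$ the identity and $\delta=2^{-t}/100$.
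By a union bound, it estimates the distances from $p$ to all members of the cover.
We output the smallest.

For (ii), we may assume $\eps\ge1/n$, since otherwise we can afford to learn $p$.
Li, Woodruff, and Yasuda~\cite{LWY21} give a linear sketch of $2^{O(m^2)}(m\eps^{-1}\log n)^{O(m)}$ bits for count vectors on $[n]^m$ with sum $\poly(n^m)$.
With probability $0.9$, it approximates the $\ell_1$ distance to the product of the marginals within a factor $1\pm\eps$.
\end{proof}

\begin{thebibliography}{BFRSW00}\small
\bibitem[ACK18]{ACK18} J.~Acharya, C.~Canonne, G.~Kamath. A chasm between identity and equivalence testing with conditional queries. \emph{Theory of Computing}, 2018.
\bibitem[AFL25]{AFL25} T.~Adar, E.~Fischer, A.~Levi. Optimal mass estimation in the conditional sampling model. arXiv:2503.12518.
\bibitem[AHLW16]{AHLW16} Y.~Ai, W.~Hu, Y.~Li, D.~Woodruff. New characterizations in turnstile streams with applications. CCC 2016.
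\bibitem[AK08]{AK08} B.~Awerbuch, R.~Kleinberg. Online linear optimization and adaptive routing. \emph{J. Comput. Syst. Sci.}, 2008.
\bibitem[BFRSW00]{BFRSW00} T.~Batu, L.~Fortnow, R.~Rubinfeld, W.~Smith, P.~White. Testing that distributions are close. FOCS 2000.
\bibitem[Can20]{Can20} C.~Canonne. A survey on distribution testing: Your data is big. But is it blue? \emph{Theory of Computing Graduate Surveys}, 2020.
\bibitem[CCK24]{CCK24} D.~Chakraborty, S.~Chakraborty, G.~Kumar. Tight lower bound on equivalence testing in conditional sampling model. SODA 2024.
\bibitem[CDVV14]{CDVV14} S.-O.~Chan, I.~Diakonikolas, G.~Valiant, P.~Valiant. Optimal algorithms for testing closeness of discrete distributions. SODA 2014.
\bibitem[CFGM16]{CFGM16} S.~Chakraborty, E.~Fischer, Y.~Goldhirsh, A.~Matsliah. On the power of conditional samples in distribution testing. \emph{SIAM J. Comput.}, 2016.
\bibitem[CRS15]{CRS15} C.~Canonne, D.~Ron, R.~Servedio. Testing probability distributions using conditional samples. \emph{SIAM J. Comput.}, 2015.
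\bibitem[DMNS06]{DMNS06} C.~Dwork, F.~McSherry, K.~Nissim, A.~Smith. Calibrating noise to sensitivity in private data analysis. TCC 2006.
\bibitem[FJOPS15]{FJOPS15} M.~Falahatgar, A.~Jafarpour, A.~Orlitsky, V.~Pichapati, A.~T.~Suresh. Faster algorithms for testing under conditional sampling. COLT 2015.
\bibitem[FMW26]{FMW26} Y.~Fei, D.~Minzer, S.~Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400.
\bibitem[GR00]{GR00} O.~Goldreich, D.~Ron. On testing expansion in bounded-degree graphs. ECCC, 2000.
\bibitem[GTZ17]{GTZ17} T.~Gouleakis, C.~Tzamos, M.~Zampetakis. Faster sublinear algorithms using conditional sampling. SODA 2017.
\bibitem[HLY19]{HLY19} K.~Hosseini, S.~Lovett, G.~Yaroslavtsev. Optimality of linear sketching under modular updates. CCC 2019.
\bibitem[Ind06]{Ind06} P.~Indyk. Stable distributions, pseudorandom generators, embeddings, and data stream computation. \emph{J. ACM}, 2006.
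\bibitem[JLY26]{JLY26} Jiang, Liu, Yu. Turnstile streaming algorithms might (still) as well be linear sketches, for polynomial-length streams. Preprint, 2026.
\bibitem[JST11]{JST11} H.~Jowhari, M.~Sa\u{g}lam, G.~Tardos. Tight bounds for $L_p$ samplers, finding duplicates in streams, and related problems. PODS 2011.
\bibitem[Kam26]{Kam26} G.~Kamath. Tight bounds for equivalence testing with non-adaptive conditional samples. arXiv:2610.11145.
\bibitem[KKP18]{KKP18} J.~Kallaugher, M.~Kapralov, E.~Price. The sketching complexity of graph and hypergraph counting. FOCS 2018.
\bibitem[KP20]{KP20} J.~Kallaugher, E.~Price. Separations and equivalences between turnstile streaming and linear sketching. STOC 2020.
\bibitem[KT19]{KT19} G.~Kamath, C.~Tzamos. Anaconda: A non-adaptive conditional sampling algorithm for distribution testing. SODA 2019.
\bibitem[LNW14]{LNW14} Y.~Li, H.~Nguyen, D.~Woodruff. Turnstile streaming algorithms might as well be linear sketches. STOC 2014.
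\bibitem[LWY21]{LWY21} Y.~Li, D.~Woodruff, T.~Yasuda. Exponentially improved dimensionality reduction for $\ell_1$: Subspace embeddings and independence testing. COLT 2021.
\bibitem[MW10]{MW10} M.~Monemizadeh, D.~Woodruff. 1-pass relative-error $L_p$-sampling with applications. SODA 2010.
\bibitem[Pan08]{Pan08} L.~Paninski. A coincidence-based test for uniformity given very sparsely sampled discrete data. \emph{IEEE Trans. Inf. Theory}, 2008.
\bibitem[TV06]{TV06} T.~Tao, V.~Vu. \emph{Additive Combinatorics}. Cambridge University Press, 2006.
\bibitem[VV11]{VV11} G.~Valiant, P.~Valiant. The power of linear estimators. FOCS 2011.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{lem:weigh}}\label{app:weigh}

Let $L=\lceil\log_2(n/\eta)\rceil$, and let $A$ be the least power of two that is at least $8\eta^{-1}\ln(4(L+1)/\eta)$.
For a small absolute constant $c$, put $\xi=c\eta^3/A$.
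Queries to empty sets are skipped, and the corresponding estimates are set to zero.

\paragraph{Calibration.}
Let $R_0=[n]$.
For $j<L$, form $R_{j+1}$ by keeping each element of $R_j$ independently with probability $1/2$.
Write $m_j=p(R_j)$.
By querying $R_j$, estimate $\rho_j=m_{j+1}/m_j$ within $\eta^2\xi/(256L)$.
With $\poly(L,1/\eta)$ samples, the estimates $\hat\rho_j$ meet this bound for all $j$ with $m_j>0$, except with probability $\eta/4$.
Put $\hat m_j=\prod_{l<j}\hat\rho_l$.
Let $H\le L$ be the largest index such that $\hat m_j\ge\eta2^{-j}/4$ for all $j\le H$.
Output $N=A2^{H+1}$, which is at most $4An/\eta\le(n/\eta)^3$.

For the analysis, let $\theta$ be the least number with $p(\{i:p(i)\le\theta\})>\eta$.
Then $\theta>\eta/n\ge2^{-L}$, and the symbols with $p(i)<\theta$ have total mass at most $\eta$.
Each of the following fails with probability at most $\eta/4$:
\begin{align}
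m_j&\le4\cdot2^{-j}/\eta&&\text{for all }j\le L,\label{eq:up}\\
m_j&\ge\eta2^{-j}/2&&\text{for all }j\le L\text{ with }2^{-j}\ge A\theta.\label{eq:low}
\end{align}
The first is the maximal inequality for the nonnegative martingale $2^jm_j$.
For the second, symbols with $p(i)\le\theta$ contribute to $m_j$ a sum of independent variables in $[0,\theta]$ with mean at least $\eta2^{-j}$.
A Chernoff bound gives failure probability at most $e^{-\eta A/8}\le\eta/(4(L+1))$ for each $j$.
Assume from now on that \eqref{eq:up} and \eqref{eq:low} hold and that the $\hat\rho_j$ meet their bound.

We claim that $\hat m_j=e^{\pm j\xi/L}m_j$ for all $j\le H$.
This holds for $j=0$.
Suppose it holds for some $j\le H$ with $j<L$, and that $\max(m_{j+1},\hat m_{j+1})\ge\eta2^{-j-1}/4$.
By \eqref{eq:up}, both $m_j$ and $\hat m_j$ are at most $8\cdot2^{-j}/\eta$, so $\max(\rho_j,\hat\rho_j)\ge\eta^2/64$.
Hence $\hat\rho_j=e^{\pm\xi/L}\rho_j$, and the bound extends to $j+1$.
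This proves the claim.

If $H<L$ and $2^{-H-1}\ge A\theta$, then \eqref{eq:low} lets us apply the same step at $j=H$.
It gives $\hat m_{H+1}\ge m_{H+1}/2\ge\eta2^{-H-1}/4$, contradicting the choice of $H$.
So $H=L$ or $2^{-H-1}<A\theta$.
In either case $1/N<\theta$, which proves (i).

\paragraph{Weighing.}
Query $S\cup R_j$ for every $j\le L$.
With $\poly(L,1/\eta)$ samples, except with probability $\eta$, we estimate
\[
\alpha_j=\frac{p(S)}{p(S\cup R_j)},\qquad\beta_j=\frac{m_j}{p(S\cup R_j)}
\]
within $\xi$ for all $j\le H$.
Let $j\le H$ be the largest index with $\hat\beta_j\ge1/4$, which exists because $\hat\beta_0=1$.
Return $\hat p(S)=\hat m_j\hat\alpha_j/\hat\beta_j$.

Since $p(S)=m_j\alpha_j/\beta_j$ and $\beta_j\ge1/5$, the error is $O(\xi m_j)$.
If $j=H$, then \eqref{eq:up} gives $m_j\le8A/(\eta N)$.
Otherwise $\beta_{j+1}\le1/2$, so $p(S)\ge m_{j+1}\ge\eta2^{-j-1}/8$, and \eqref{eq:up} gives $m_j\le64p(S)/\eta^2$.
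In both cases the error is $O(\xi A/\eta^2)(p(S)+1/N)$.
For small enough $c$, this proves (ii).\qed

\section{Proof of Lemma~\ref{lem:stream}}\label{app:stream}

There are finitely many automata with $2^s$ states.
Let streams act on the disjoint union of their state sets.
Among streams with sum zero, choose $\alpha$ whose image $I$ is smallest.
For any stream $\beta$, the concatenation $\beta\alpha$ maps $I$ into $I$.
It does so bijectively, since otherwise $\alpha\beta\alpha$ followed by the negation of $\beta$ would have sum zero and a smaller image.

For $x\in\Z^{kn}$, let $H_x$ be the set of permutations of $I$ induced by streams $\beta\alpha$ with sum $x$.
These sets are nonempty and satisfy $H_xH_y\subseteq H_{x+y}$.
It follows that $H_0$ is a group, that each $H_x$ is both a left and a right coset of $H_0$, and that $H_xH_y=H_{x+y}$.

On input $x$, consider the random stream $\alpha\beta\alpha$, where $\beta\alpha$ has sum $x$ and induces a uniform element of $H_x$.
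This stream is independent of the seed, so the algorithm succeeds on it with probability $\pi$.
We simulate the run exactly.

Fix the seed, and suppose the final states of passes $1,\dots,t-1$ have been sampled.
They determine the start states of passes $1,\dots,t$.
Let $\mathbf v\in I^t$ list the states of these $t$ automata after reading $\alpha$.
Run in parallel on the whole stream, the automata end in a uniform element of $\mathbf vH_x$, which is an orbit of $H_0$.
The group $\Z^{kn}$ acts on these orbits, and there are at most $2^{ts}$ of them.
So the stabilizer $\Lambda$ of $\mathbf vH_0$ has index at most $2^{ts}$, and $x\bmod\Lambda$ determines $\mathbf vH_x$.

In round $t$, the sketch measures $x\bmod\Lambda$.
It then draws a uniform element of $\mathbf vH_x$, conditioned on its first $t-1$ coordinates being the states already sampled.
The last coordinate has the correct conditional law for the final state of pass $t$.
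The total size is at most $\sum_{t\le r}ts\le r^2s$ bits.\qed

\end{document}
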